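# SINGULAR FIBRES OF CALABI–YAU FIBRATIONS AND THE WEIL–PETERSSON POTENTIAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayakawa determined which degenerations of Calabi–Yau manifolds lie at finite Weil–Petersson distance. We ask when periods distinguish a singular fibre from a smooth one. If the total space is smooth with relatively trivial canonical bundle, we show that they always do, in every dimension and for arbitrary singularities of the fibre. A fibre is smooth if and only if the periods have no monodromy near it. Hence the discriminant is a hypersurface. Over a disk, we show that the exact regularity of the Weil–Petersson potential is given by the minimal exponent of the central fibre.

**Contents.** Introduction. 1. Regular fibrations and the Weil–Petersson potential. 2. Limiting mixed Hodge structure. 3. Central fibre and the $V$-filtration. 4. Examples.

## Introduction

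Hayakawa [Ha] and Wang [Wa] proved that a semistable degeneration of Calabi–Yau $n$-folds is at finite Weil–Petersson distance exactly when some component of the central fibre carries a holomorphic $n$-form. By [Wa], [To] and [Ta], this means that after a base change there is a model whose central fibre has canonical singularities.

These criteria do not separate singular limits from smooth ones. For abelian varieties that is done by the Néron–Ogg–Shafarevich criterion, and for K3 surfaces by the theorem of Kulikov, Persson and Pinkham. In higher dimension a Calabi–Yau family can have trivial monodromy and no smooth filling [Wa], [CvS].

We show that this failure requires a singular total space. Call $f:X\to S$ a *regular Calabi–Yau fibration* if it is a projective surjective map of connected complex manifolds, with connected fibres, and $K_X$ is trivial in a neighbourhood of each fibre. The fibres may be reducible or non-reduced, and $f$ need not be flat.

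Let $n\ge1$ be the relative dimension. Over the smooth locus, let $\mathbb V\subset R^nf_*\mathbf Q$ be the smallest variation of Hodge structure containing $H^{n,0}$. A generator of $K_{X/S}$ gives volume forms $\Omega_s$ on the smooth fibres, and $-\log\|\Omega_s\|^2$ is a potential for the Weil–Petersson form.

**Theorem.** *Let $f:X\to S$ be a regular Calabi–Yau fibration.*

1. *The map $f$ is smooth over $s$ if and only if $\mathbb V$ has trivial monodromy near $s$. The set of critical values of $f$ is empty or of pure codimension one. More precisely, the characteristic variety of the minimal extension of $\mathbb V$ consists of all $\xi\in T^*_sS$ such that $f^*\xi$ vanishes at some point of $f^{-1}(s)$.*

2. *Let $S$ be a disk, and let $X_0$ be singular with minimal exponent $\alpha$. Then*
$$\|\Omega_t\|^2=A(t)+|t|^{2(\alpha-1)}\Big(\log\frac1{|t|}\Big)^k\big(c+o(1)\big),$$
*where $A$ is real analytic, $c\neq0$, $k\ge0$, and $k\ge1$ if $\alpha$ is an integer. The potential is of class $C^m$ at $0$ if and only if $m<2(\alpha-1)$.*

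So over a disk the potential is continuous exactly when $X_0$ has canonical singularities. It is $C^{2j}$ exactly when $X_0$ is $j$-rational, and $C^{n-1}$ exactly when $X_0$ is smooth.

Part 1 needs only that $K_X$ be relatively generated by sections. For such projective maps it proves, already with rational coefficients, the conjecture of Fernández de Bobadilla and Kollár [BK] that a homology fibre bundle with smooth total space is smooth. Purity of the discriminant was known for families of curves [Do] and for Lagrangian fibrations [HO]. It is false for general maps of manifolds.

The closest earlier work is the following.

- The upper bound on the characteristic variety is due to Kashiwara [Ka]; see [PS] and [MS] for its use in geometry.
- For isolated critical points, the leading exponent of local periods goes back to Varchenko [Va].
- The relation of the minimal exponent to limiting Hodge structures is studied in [KL] and [FL].
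- The idea of using the polarization on the lowest Hodge piece to exclude cancellation appears in the work of Davis, Lőrincz and Yang [DLY] on poles of archimedean zeta functions.

Our point is that the Calabi–Yau form gives a nonzero *global* section of the lowest Hodge piece of the vanishing cycles. Such a section survives in cohomology, whatever the singular locus looks like. Given Saito's theory, the proofs are then short.

The result stops short of a criterion for all minimal models, which may have singular total space. In particular, we do not decide whether every singular canonical limit of Calabi–Yau threefolds has a vanishing cycle with nonzero period.

Section 1 fixes notation. Section 2 extends Hayakawa's computation of $\|\Omega_t\|^2$ to the first singular term. Section 3 finds that term on the central fibre and proves the Theorem. Section 4 gives examples.

## 1. Regular fibrations and the Weil–Petersson potential

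Let $f:X\to S$ be a projective surjective map of connected complex manifolds, of relative dimension $n\geq 1$. Its set $D$ of critical values is a proper analytic subset. Put $S^\circ=S\setminus D$.

**Definition 1.1.** Let $\mathbb V$ be the smallest rational subvariation of $R^nf_*\mathbf Q|_{S^\circ}$ containing $H^{n,0}$. It consists of primitive classes, so the cup product polarizes it. We write
$$\langle x,y\rangle=i^{n^2}\int x\wedge\bar y.$$
Let $\mathcal M$ be the minimal extension of $\mathbb V$ to a filtered $\mathcal D_S$-module. We index its Hodge filtration so that $F_k=F^{n-k}$ over $S^\circ$.

**Definition 1.2.** The set of *critical covectors* is
$$\Lambda_f=\{(s,\xi)\in T^*S:\ (f^*\xi)_x=0\text{ for some }x\in f^{-1}(s)\}.$$
It contains the zero section, and $s\in D$ if and only if $\Lambda_f$ contains a nonzero covector at $s$.

We work locally on $S$ and trivialize $K_S$ by coordinates. A section $\sigma$ of $f_*K_X$ then gives $n$-forms $\Omega_s$ on the smooth fibres. If $\sigma$ vanishes nowhere, the *Weil–Petersson potential* is $-\log\langle\Omega_s,\Omega_s\rangle$.

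**Theorem (Saito, Kashiwara).** *The direct image $\mathcal H=\mathcal H^0f_+\mathcal O_X$ underlies a polarizable pure Hodge module extending $R^nf_*\mathbf Q|_{S^\circ}$. One has $F_{-1}\mathcal H=0$ and $F_0\mathcal H=f_*K_X$. The characteristic variety $\operatorname{Ch}(\mathcal H)$ is contained in $\Lambda_f$.*

*Proof.* See [Sa1, 5.3.1] and [Ka]. ∎

**Lemma 1.3.** *The module $\mathcal M$ is a filtered direct summand of $\mathcal H$. Moreover $F_0\mathcal M=f_*K_X$ and $\operatorname{Ch}(\mathcal M)\subset\Lambda_f$.*

*Proof.* The polarization and the decomposition by strict support give $\mathcal H=\mathcal M\oplus\mathcal H'$ as Hodge modules. The sheaf $F_0\mathcal H'$ vanishes over $S^\circ$. It is contained in the torsion-free sheaf $f_*K_X$, so it is zero. The last assertion follows from $\mathcal M\subset\mathcal H$. ∎

**Definition 1.4.** Let $g$ be a nonconstant function vanishing at $x\in X$, with local Bernstein–Sato polynomial $b_x(s)$. The *minimal exponent* $\alpha_x(g)$ is the negative of the largest root of $b_x(s)/(s+1)$. It is $\infty$ if this quotient is constant. For a fibre $X_0=g^{-1}(0)$ over a disk, the minimal exponent is $\min_{x\in X_0}\alpha_x(g)$.

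We use the following properties; see [Sa3], [MP] and [FL].

- The function $x\mapsto\alpha_x(g)$ is lower semicontinuous and takes locally finitely many values.
- It is finite exactly at the critical points of $g$. There it is rational and $0<\alpha_x(g)\le\frac12\dim X$.
- The hypersurface $g=0$ is $j$-rational at $x$ if and only if $\alpha_x(g)>j+1$. For $j=0$ this means rational, or equivalently canonical, singularities.

## 2. Limiting mixed Hodge structure

In this section $S$ is a disk with coordinate $t$, and $D\subset\{0\}$.

Let $H$ be the space of multivalued flat sections of $\mathbb V_{\mathbf C}$. Write the monodromy as $T=T_sT_u$, and put $N=\log T_u$ and $R=-N/2\pi i$. Let $H_\lambda$ be the $\lambda$-eigenspace of $T_s$. Different eigenspaces are orthogonal for $\langle\ ,\ \rangle$, and $R$ is self-adjoint.

A section of $\mathcal M$ has a convergent expansion
$$\sum_{\gamma\in\mathbf Q} t^{\gamma+R}a_\gamma,\qquad a_\gamma\in H_{e^{-2\pi i\gamma}}.$$
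It lies in the step $V^\beta\mathcal M$ of the Kashiwara–Malgrange filtration if and only if all its exponents satisfy $\gamma\ge\beta-1$. We then call $a_{\beta-1}$ its leading coefficient.

**Theorem (Schmid, Saito).** *The space $H$ carries a limiting mixed Hodge structure $(W,F_\infty)$, polarized by $N$ and preserved by $T_s$. For $0<\beta\le1$, the leading coefficients of the sections of $F_k\mathcal M\cap V^\beta\mathcal M$ form the space $F_\infty^{n-k}\cap H_{e^{-2\pi i\beta}}$.*

*Proof.* See [Sch, 6.16] and [Sa1, §3.2]. ∎

For $p=n$, the next lemma is the argument of [Ha, Theorem 2.5].

**Lemma 2.1.** *Suppose that $N(F_\infty^{p+1}\cap H_\lambda)=0$. Let $0\ne b\in F^p_\infty\cap H_\lambda$, and let $k$ be the largest integer with $N^kb\neq0$. If $k\ge1$, or if $F_\infty^{p+1}\cap H_\lambda=0$, then $\langle N^kb,b\rangle\neq0$.*

*Proof.* Let $H_\lambda=\bigoplus I^{i,j}$ be Deligne's splitting. Then $F^p_\infty\cap H_\lambda=\bigoplus_{i\ge p}I^{i,j}$ and $NI^{i,j}\subset I^{i-1,j-1}$.

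For $i\ge p$ we have $NI^{i+1,j+1}=0$. By the Lefschetz decomposition, $I^{i,j}$ maps isomorphically onto the primitive classes of type $(i,j)$ in $Gr^W_{i+j}H_\lambda$. So $I^{i,j}=0$ unless $\ell=i+j-n\ge0$. In that case $N^\ell$ is injective on $I^{i,j}$ and $N^{\ell+1}$ kills it. If $i>p$, then $N$ kills $I^{i,j}$, so only $\ell=0$ occurs.

Hence $b\in W_{n+k}$, and its image in $Gr^W_{n+k}$ is nonzero and primitive. Under either hypothesis this image has the single type $(p,n+k-p)$. The polarization is definite on primitive classes of one type. ∎

**Proposition 2.2.** *Write $\alpha=q+\beta>0$, with $q\geq 0$ an integer and $0\le\beta<1$. Let $\Omega\in F_0\mathcal M$, and suppose that*
$$F_{q-1}\mathcal M\subset V^1\mathcal M,\qquad \partial_t^q\Omega\in V^\beta\mathcal M\setminus V^{>\beta}\mathcal M.\tag{1}$$
*Put $I(t)=\langle\Omega_t,\Omega_t\rangle$. Then:*

1. *The number $e^{-2\pi i\alpha}$ is an eigenvalue of $T$. If $\alpha\in\mathbf Z$, then $N\ne0$ on $H_1$.*
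2. *We have $I(t)=A(t)+|t|^{2(\alpha-1)}(\log\frac1{|t|})^k(c+o(1))$, with $A$ real analytic and $c\ne0$. If $\alpha\in\mathbf Z$, then $k\ge1$.*
3. *For an integer $m\ge0$, the function $I$ extends to a $C^m$ function if and only if $m<2(\alpha-1)$.*

*Proof.* Write $\Omega=\sum t^{\gamma+R}a_\gamma$. By (1), all exponents satisfy $\gamma>-1$. Call a nonzero term *regular* if $\gamma$ is an integer and $Ra_\gamma=0$, and *singular* otherwise. We have
$$\partial_t^q\big(t^{\gamma+R}a_\gamma\big)=t^{\gamma-q+R}\prod_{j=0}^{q-1}(\gamma-j+R)\,a_\gamma .$$
At most one factor of the product equals $R$, and the others are invertible. So a singular term has nonzero $q$-th derivative. By (1), every singular term has $\gamma\ge\gamma_0:=\alpha-1$.

Put $a=a_{\gamma_0}$ and $\lambda=e^{-2\pi i\alpha}$. By (1) again, the term with exponent $\gamma_0$ has nonzero $q$-th derivative. Thus $a\neq0$. If $\beta=0$, then $\gamma_0=q-1$, and so $Ra\ne0$. This proves 1.

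Let $k$ be the largest integer with $R^ka\ne0$. We claim that
$$\langle R^ka,a\rangle\ne0.\tag{2}$$

Suppose first that $\beta>0$. The leading coefficient of $\partial_t^q\Omega$ is
$$b=\prod_{j=0}^{q-1}(\gamma_0-j+R)\,a\in F_\infty^{n-q}\cap H_\lambda.$$
Since $F_{q-1}\mathcal M\subset V^1\mathcal M\subset V^{>\beta}\mathcal M$, we have $F_\infty^{n-q+1}\cap H_\lambda=0$.

Suppose next that $\beta=0$, so that $q\geq 1$. The leading coefficient of $\partial_t^{q-1}\Omega\in V^1\mathcal M$ is
$$b=\prod_{j=0}^{q-2}(\gamma_0-j+R)\,a\in F_\infty^{n-q+1}\cap H_1,$$
and $Nb\neq0$. Any $e\in F_\infty^{n-q+2}\cap H_1$ is the leading coefficient of some $u\in F_{q-2}\mathcal M\cap V^1\mathcal M$. The derivative $\partial_tu$ lies in $F_{q-1}\mathcal M\subset V^1\mathcal M$, so its term $t^{-1+R}Re$ vanishes. Hence $N(F_\infty^{n-q+2}\cap H_1)=0$.

In both cases Lemma 2.1 applies to $b$, and $b=P(R)a$ for a polynomial $P$ with $P(0)\ne0$. Since $R^{k+1}a=0$, we get
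$$0\neq\langle R^kb,b\rangle=|P(0)|^2\langle R^ka,a\rangle.$$
This proves (2).

Now expand
$$I(t)=\sum_{\gamma-\gamma'\in\mathbf Z}t^\gamma\,\bar t^{\,\gamma'}\big\langle e^{R\log|t|^2}a_\gamma,a_{\gamma'}\big\rangle .$$
If either of the two terms is regular, the summand is a monomial in $t$ and $\bar t$. These summands add up to a real analytic function $A$.

In the other summands $\gamma,\gamma'\ge\gamma_0$. They add up to a finite sum of functions
$$|t|^{2\gamma}(\log|t|)^jA_{\gamma,j}(t),\qquad\gamma\ge\gamma_0,\tag{3}$$
with $A_{\gamma,j}$ real analytic. By (2), the dominant part of this sum is
$$|t|^{2\gamma_0}\,\frac{(\log|t|^2)^k}{k!}\,\langle R^ka,a\rangle .$$
This proves 2.

The functions (3) are $C^m$ for $m<2\gamma_0$. Conversely, suppose that $I$ is $C^m$ with $m\ge2\gamma_0$. By Taylor's formula, the mean of $I-A$ over the circle $|t|=r$ is a polynomial in $r^2$ plus $o(r^m)$. By 2, this mean is asymptotic to $c\,r^{2\gamma_0}(\log\frac1r)^k$. That is impossible, because either $\gamma_0\notin\mathbf Z$ or $k\ge1$. ∎

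## 3. Central fibre and the $V$-filtration

We now derive (1) from the singularities of the fibre. Choose local coordinates $S=S'\times\Delta$, with $t$ the coordinate on the disk $\Delta$, and write $f=(f',g)$.

The direct image of $\mathcal O_X$ under the graph of $g$ is
$$\mathcal B=\bigoplus_{j\ge0}\mathcal O_X\,\partial_t^j\delta,\qquad F_k\mathcal B=\bigoplus_{j\le k}\mathcal O_X\,\partial_t^j\delta .$$
Let $V^\bullet$ denote the Kashiwara–Malgrange filtration along $t=0$. It is indexed so that $\partial_tt-\beta$ is nilpotent on $Gr_V^\beta$, as in Section 2.

**Theorem (Saito).** *For an integer $p\ge0$ and $0<\beta\le1$, the section $\partial_t^p\delta$ lies in $V^\beta\mathcal B$ near $x$ if and only if $\alpha_x(g)\ge p+\beta$.*

*Proof.* See [Sa4] or [MP]. ∎

We have $\mathcal H=\mathcal H^0(f'\times\mathrm{id})_+\mathcal B$. For $\sigma\in f_*K_X$, the section $\sigma\otimes\partial_t^j\delta$ represents $\partial_t^j\sigma\in\mathcal H$.

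**Theorem (Saito's direct image theorem).**

(a) *The filtrations $F$ and $V$ of $\mathcal H$ are induced by those of $\mathcal B$, and $Gr_V^\beta\mathcal H=\mathcal H^0f'_+Gr_V^\beta\mathcal B$.*

(b) *For $0\le\beta<1$, the direct image of $(Gr^\beta_V\mathcal B,F)$ is strict.*

*Proof.* See [Sa1, 3.3.17 and 5.3.1] and [Sa2, 2.14]. ∎

We use two consequences. First, the $k$-th step of the direct image complex involves only the sheaves $F_j\mathcal B$ with $j\le k$. So (a) gives
$$F_k\mathcal B\subset V^1\mathcal B\ \Longrightarrow\ F_k\mathcal H\subset V^1\mathcal H.\tag{4}$$

Second, suppose that $F_{q-1}Gr_V^\beta\mathcal B=0$. Then the $q$-th step of the complex in (b) is $Rf_*(K_X\otimes F_qGr_V^\beta\mathcal B)$. Strictness gives an injection
$$f_*\big(K_X\otimes F_qGr^\beta_V\mathcal B\big)\hookrightarrow Gr_V^\beta\mathcal H.\tag{5}$$

**Proposition 3.1.** *Let $t(s)=0$, and suppose that $g$ has a critical point on $f^{-1}(s)$. Let $\alpha$ be the minimum of $\alpha_x(g)$ on $f^{-1}(s)$, attained at $x_0$. Write $\alpha=q+\beta$ with $q\in\mathbf Z$ and $0\le\beta<1$. Let $\sigma\in(f_*K_X)_s$ satisfy $\sigma(x_0)\ne0$. Then at $s$,*
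$$F_{q-1}\mathcal M\subset V^1\mathcal M,\qquad\partial_t^q\sigma\in V^\beta\mathcal M\setminus V^{>\beta}\mathcal M .$$

*Proof.* By semicontinuity and properness, we may shrink $S$ so that $\alpha_x(g)\ge\alpha$ on all of $g^{-1}(0)$.

Since $\alpha\ge q$, Saito's criterion gives $\partial_t^j\delta\in V^1\mathcal B$ for $j<q$. Thus $F_{q-1}\mathcal B\subset V^1\mathcal B$. The first assertion follows from (4) and Lemma 1.3. As $\beta<1$, we also get $F_{q-1}Gr_V^\beta\mathcal B=0$.

Next, $\partial_t^q\delta\in V^\beta\mathcal B$. For $\beta>0$ this is the criterion. For $\beta=0$ it follows from $\partial_tV^1\subset V^0$. On the other hand, $\partial_t^q\delta\notin V^{>\beta}\mathcal B$ at $x_0$, since otherwise $\alpha_{x_0}(g)>\alpha$.

Hence $\sigma\otimes\partial_t^q\delta$ defines a section of $K_X\otimes F_qGr_V^\beta\mathcal B$ on a neighbourhood of the whole fibre. Its germ at $x_0$ is nonzero, because $\sigma$ generates $K_X$ there. By (5), the element $\partial_t^q\sigma\in V^\beta\mathcal H$ has nonzero image in $(Gr_V^\beta\mathcal H)_s$.

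By Lemma 1.3, this element lies in the summand $\mathcal M$. The $V$-filtration respects direct sums, so the second assertion follows. ∎

We can now prove the main results.

**Theorem 3.2.** *Let $f:X\to S$ be a projective surjective map of connected complex manifolds, and suppose that $f^*f_*K_X\to K_X$ is surjective. Then*
$$\operatorname{Ch}(\mathcal M)=\Lambda_f.$$

*Proof.* One inclusion is Lemma 1.3. Since $f_*K_X\ne0$, we have $\mathbb V\neq0$, so $\operatorname{Ch}(\mathcal M)$ contains the zero section.

Let $(s,\xi)\in\Lambda_f$ with $\xi\neq0$. Choose coordinates centred at $s$ with $\xi=dt$. Then $g=t\circ f$ has a critical point on $f^{-1}(s)$. By hypothesis there is a section $\sigma$ as in Proposition 3.1. Hence $Gr_V^\beta\mathcal M\ne0$ at $s$ for some $\beta<1$.

If $(s,\xi)$ were not in $\operatorname{Ch}(\mathcal M)$, the hypersurface $t=0$ would be non-characteristic for $\mathcal M$ near $s$. The $V$-filtration would then be $t$-adic, with $V^1\mathcal M=\mathcal M$. This is a contradiction. ∎

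**Corollary 3.3.** *Let $f$ be as in Theorem 3.2.*

1. *The map $f$ is smooth over $s$ if and only if $\mathbb V$ is a constant local system on $U\setminus D$ for some ball $U\ni s$.*
2. *The set $D$ is empty or of pure codimension one.*
3. *Two such maps to $S$ whose local systems $\mathbb V$ are generically isomorphic have the same critical values and the same critical covectors.*

*Assertion 2 also holds if, instead, some power of $K_X$ is trivial near each fibre.*

*Proof.* If $\mathbb V$ is constant on $U\setminus D$, then $\mathcal M|_U$ is a flat bundle. Its characteristic variety is the zero section, so $D\cap U=\emptyset$ by Theorem 3.2. The converse is clear. This proves 1.

At a general point of a component of $D$ of codimension at least two, $U\setminus D$ is simply connected. This contradicts 1, and proves 2.

Assertion 3 holds because the $\mathcal D$-module $\mathcal M$ depends only on the local system.

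Finally, suppose that a power of $K_X$ is trivial over a ball $U$. Then $f^{-1}(U)$ has a finite étale cover with trivial canonical bundle and the same critical values. Each component of this cover is projective and surjective over $U$. Apply 2 to each component. ∎

**Theorem 3.4.** *Let $f$ be a regular Calabi–Yau fibration over a disk, and let $X_0$ be singular with minimal exponent $\alpha$. Then all conclusions of Proposition 2.2 hold for $I(t)=\|\Omega_t\|^2$. The Weil–Petersson potential is $C^m$ at $0$ if and only if $m<2(\alpha-1)$.*

*Proof.* Apply Proposition 3.1 with $S'$ a point and $\sigma$ a generator of $K_X$. This gives (1), so Proposition 2.2 applies.

If $\alpha\le1$, then $I(t)\to\infty$, and the potential is not continuous.

If $\alpha>1$, then $I$ is continuous and $X_0$ is reduced. Integrating over a chart in which $f$ is a submersion shows that $I(0)>0$. Hence $-\log I$ has the same regularity as $I$. ∎

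This completes the proof of the Theorem in the Introduction.

**Corollary 3.5.** *A regular Calabi–Yau fibration is smooth over an open set $U\subset S$ if and only if its local Weil–Petersson potentials extend to $C^{n-1}$ functions on $U$.*

*Proof.* Necessity is clear. Conversely, suppose that $s\in D\cap U$. Choose coordinates $(z,t)$ centred at $s$ such that the disk $z=0$ is not contained in $D$. Since $D$ is a hypersurface, every nearby disk $z=z_0$ meets $D$ in a nonempty finite set.

By Sard's theorem we may take $z_0$ to be a regular value of $z\circ f$. The preimage of this disk is then a manifold, and its canonical bundle is trivial by adjunction. So it is a regular Calabi–Yau fibration with a singular fibre.

That fibre has $2(\alpha-1)\le n-1$. By Theorem 3.4, the potential is not $C^{n-1}$ on the disk. ∎

*Remark 3.6.* The number $e^{-2\pi i\alpha}$ is an eigenvalue of a rational matrix of size at most $b_n(X_t)$, and $0<\alpha\le(n+1)/2$. So only finitely many exponents $\alpha$ occur for given $n$ and bounded $b_n$. For $n\le4$, the preprint [Xu] bounds $b_n$ in terms of $n$ alone.

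## 4. Examples

In Cases 1–4, $f$ is a regular Calabi–Yau fibration over a disk.

*Case 1. Elliptic curves.* The fibres $I_b$ with $b\geq1$ have $\alpha=1$, and $\|\Omega_t\|^2$ grows like $\log\frac1{|t|}$. The types $II,III,IV,I_b^*,IV^*,III^*,II^*$ have
$$\alpha=\tfrac56,\ \tfrac34,\ \tfrac23,\ \tfrac12,\ \tfrac13,\ \tfrac14,\ \tfrac16.$$
Theorem 3.4 recovers the monodromy eigenvalues in Kodaira's table.

*Case 2. K3 surfaces.* Let $X_0$ have rational double points, and let $h$ be the largest of their Coxeter numbers. Then $\alpha=1+1/h$ and the monodromy is finite. Hence
$$\|\Omega_t\|^2=A(t)+|t|^{2/h}(c+o(1)).$$

*Case 3. Nodes.* Here $\alpha=(n+1)/2$, the largest possible value. By the Picard–Lefschetz formula, $T^2=1$ for even $n$ and $(T-1)^2=0$ for odd $n$. So the first singular term of $\|\Omega_t\|^2$ is a nonzero multiple of
$$|t|^{n-1}\quad(n\text{ even}),\qquad |t|^{n-1}\log|t|\quad(n\text{ odd}).$$
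For $n=3$ this is the conifold behaviour of [CGH]. For $n\ge2$ the potential is $C^{n-2}$, so the order $n-1$ in Corollary 3.5 is sharp.

*Case 4. A curve of singularities.* Let $n=3$, and suppose that near its critical points $f$ has one of the forms
$$t=x^2+y^2+z^2,\qquad t=x^2+y^2+z^2w.$$
Both have $\alpha=3/2$. So $-1$ is an eigenvalue of the monodromy on $\mathbb V$, whatever the genus of the double curve and the number of pinch points.

*Case 5. The hypotheses are needed.*

- **Smoothness of $X$.** Pull back a nodal degeneration of even dimension by $t=u^2$. The monodromy becomes trivial and the central fibre stays singular. The total space is now singular.
- **Generation of $K_X$, for the smoothness criterion.** A smoothing of a curve with one separating node has trivial monodromy, and can have smooth total space. Every section of $K_X$ vanishes at the node. A multiple fibre of type ${}_mI_0$ shows that torsion $K_X$ does not suffice either.
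- **A condition on $K_X$, for purity.** The universal hyperplane section of $\mathbf P^1\times\mathbf P^2\subset\mathbf P^5$ has smooth total space. Its discriminant is the dual variety, which has codimension two.
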